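\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\Ekt{\mathbb{E}(\kappa,\tau)}\def\nil{\mathrm{Nil}_3}\def\slt{\widetilde{SL_2}(\R)}
\def\A{\mathcal{A}}\def\M{\mathcal{M}}\def\tr{\operatorname{tr}}

\begin{document}

\begin{center}
{\Large\bf Non-periodic embedded annuli of constant mean curvature in $\nil$ and $\slt$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In Euclidean and hyperbolic space, properly embedded annuli of supercritical constant mean curvature are Delaunay surfaces, and all embedded annular ends converge to one of them. We prove that no theorem of this kind holds in the Heisenberg space, nor in the universal cover of the special linear group when the bundle curvature is large. We parametrize all the annuli close to a non-resonant vertical cylinder; in the Heisenberg space, the dimension of this family tends to infinity as the mean curvature tends to zero. Above an explicit value of the mean curvature all these annuli are periodic. Below it, apart from countably many values, there are properly embedded annuli with finite isometry group whose ends are not asymptotic to any periodic surface.
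\end{abstract}

\section{Introduction}

Much of the global theory of surfaces with constant mean curvature $H>0$ ($H$-surfaces) in $\R^3$ rests on a theorem of Korevaar, Kusner and Solomon \cite{KKS}. It says that a properly embedded $H$-annulus is a Delaunay unduloid or a cylinder, and that every properly embedded annular end converges to one of these. The same holds in $\mathbb{H}^3$ for $H>1$ \cite{KKMS}.

In the homogeneous spaces $\Ekt$, rotational Delaunay surfaces exist whenever $4H^2+\kappa>0$ \cite{Tom,Gor,Tor}, and Bueno \cite{Bue} has shown that they persist for a large class of prescribed mean curvatures. In $\mathbb{H}^2\times\R$, Mazet \cite{Maz} proved that they are the only properly embedded annuli within bounded distance of a vertical geodesic. There are also examples around other axes, such as the helicoidal surfaces of $\nil$ \cite{FMP} and the horizontal unduloids of the product spaces \cite{MaTo}. All these surfaces are periodic. They suggest that, in a homogeneous space, the embedded annuli should be periodic surfaces described by a necksize and the direction of an axis. See Meeks' conjecture in \cite[Conjecture 4.22]{MePe}, and its discussion for $\mathbb{H}^2\times\R$ in \cite{Vrz}.

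We show that this picture breaks down in $\nil$ and $\slt$, already arbitrarily close to a vertical cylinder.

Throughout the paper $\kappa\le0$, $\tau>0$, $H>0$ and $4H^2+\kappa>0$. In the cylindrical coordinates $(x,\vartheta,z)$ of Section \ref{spaces}, the vertical cylinder $\mathcal{C}$ of mean curvature $H$ is $\{x=x_0\}$. We put
\begin{equation}\label{cN}
x_0=\frac{2}{\sqrt{4H^2+\kappa}+2H},\qquad c=\tau x_0,\qquad N=\lfloor\sqrt{1+c^2}\rfloor .
\end{equation}

\begin{defi}
For small $\delta>0$, $\A_\delta$ is the set of $H$-surfaces $\{x=x_0+u(\vartheta,z)\}$ with $\|u\|_{C^3(\mathbb{S}^1\times\R)}<\delta$, endowed with the topology of smooth convergence on compact sets.

A \emph{screw motion} is a rotation around a vertical axis followed by a non-zero vertical translation. A surface of $\A_\delta$ is \emph{periodic} if some screw motion preserves it. It \emph{has an asymptotically periodic end} if its images under the positive powers of some screw motion converge on compact sets.
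\end{defi}

The elements of $\A_\delta$ are properly embedded annuli. Our first result parametrizes all of them.

\begin{teo}\label{teo1}
Suppose that $\sqrt{1+c^2}\notin\Z$. The space of bounded Jacobi fields of $\mathcal{C}$ has dimension $4N+2$. For every small $\delta>0$ there is a homeomorphism $w\mapsto u_w$ from a neighborhood of the origin in this space onto $\A_\delta$, with $u_w=w+O(|w|^2)$ on compact sets.
\end{teo}

In $\nil$ we have $c=\tau/(2H)$. Hence the dimension of the space of properly embedded $H$-annuli is unbounded as $H\to0$. The isometry group and two Delaunay parameters account for only six dimensions, which is the case $N=1$. Our main result says that the behavior of the annuli changes exactly when $N$ reaches $2$, that is, at $c=\sqrt3$.

\begin{teo}\label{teo2}
The following hold in $\nil$ and $\slt$.
\begin{itemize}
\item[1.] If $c<\sqrt3$ and $\delta$ is small, every surface of $\A_\delta$ is periodic, and is determined up to congruence by two real parameters.
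\item[2.] If $c>\sqrt3$ and $\sqrt{1-N^2/(1+c^2)}$ is irrational, then every $\A_\delta$ contains uncountably many pairwise non-congruent annuli that have finite isometry group and no asymptotically periodic end.
\end{itemize}
\end{teo}

In $\nil$, Item 2 applies to all but countably many $H\in(0,\tau/(2\sqrt3))$; for instance, to $H=\tau/4$. In $\slt$ it applies when $4\tau^2>-3\kappa$, to all but countably many $H$ with
$$
\frac{\sqrt{-\kappa}}{2}<H<\frac{4\tau^2-3\kappa}{8\sqrt3\,\tau}.
$$
So both the uniqueness and the asymptotic parts of the theorem of Korevaar, Kusner and Solomon fail in these spaces, and no list of periodic surfaces can repair them.

The proofs treat the height as a time variable. The bounded Jacobi fields of $\mathcal{C}$ are then the oscillation modes of a finite-dimensional system around an equilibrium. The extra modes come from the holonomy of the fibration. The analogous Jacobi fields of the Clifford tori in the Berger spheres were used in \cite{LLP} to obtain bifurcation results. The difficulty is to show that a solution exciting several modes stays close to $\mathcal{C}$ for all heights, since the Hessian of the natural conserved quantity, the vertical flux, is indefinite. We find a positive definite first integral instead.

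This integral comes from a complex sinh-Gordon equation. An equation of this type was found in $\nil$ by Berdinsky \cite{Ber}, and we derive the version we need. The use of its monodromy follows the spectral theory of constant mean curvature cylinders, see e.g. \cite{HKS}. The idea that spectral gaps measure the amplitudes of the modes is classical for Hill's equation \cite{McTr}.

Our results are local around $\mathcal{C}$. We do not classify the annuli far from it, we leave open the countable set of values excluded in Item 2, and we do not settle the Alexandrov problem for compact surfaces in these spaces.

The paper is organized as follows. In Section \ref{sec2} we recall the spaces $\Ekt$ and associate a family of flat connections to each $H$-surface. In Section \ref{sec3} we study graphs over $\mathcal{C}$: we compute the Jacobi fields, define the phase space and find its first integrals. Theorem \ref{teo1} is proved in Section \ref{sec4}, and Theorem \ref{teo2} in Section \ref{sec5}.

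\section{Constant mean curvature surfaces in the $\Ekt$ spaces}\label{sec2}

\subsection{The $\Ekt$ spaces.}\label{spaces}
We use the model given in cylindrical coordinates by
$$
\lambda^2(dx^2+x^2d\vartheta^2)+(dz-\tau\lambda x^2d\vartheta)^2,\qquad \lambda=\frac{4}{4+\kappa x^2},\qquad 4+\kappa x^2>0 .
$$
It is $\nil$ for $\kappa=0$ and $\slt$ for $\kappa<0$. The field $\xi=\partial_z$ is a unit Killing field. With the orientation of $(\partial_x,\partial_\vartheta,\partial_z)$ it satisfies $\overline\nabla_X\xi=\tau X\times\xi$; see \cite{Dan}.

Every isometry projects to an isometry of the base $\mathbb{M}^2(\kappa)$. Among those that preserve the axis $\{x=0\}$, the rotations and vertical translations generate a subgroup of index two. We denote by $K_1,K_2$ two Killing fields that are horizontal along the axis and project to orthogonal unit infinitesimal translations through the origin. They commute with $\xi$, and the rotations around the axis act on their span in the standard way.

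We will use the constants
$$
a=4H^2+\kappa>0,\qquad b=4\tau^2-\kappa>0,\qquad M=\sqrt{H^2+\tau^2},
$$
which satisfy $a+b=4M^2$.

\subsection{A complex sinh-Gordon equation.}
Let $\Sigma$ be an $H$-surface with metric $g$, Gauss curvature $K$, unit normal $\eta$ and angle function $\nu=\langle\eta,\xi\rangle$. Let $\xi^\top$ be the tangent part of $\xi$, and put
\begin{equation}\label{defT}
T=\frac1M\left(H\xi^\top+\tau\,\eta\times\xi^\top\right).
\end{equation}
By Daniel's correspondence \cite[Theorem 5.2]{Dan}, $\Sigma$ is locally isometric to a surface of constant mean curvature $M$ in $\mathbb{H}^2(-b)\times\R$ whose angle function is $\nu$ and whose height function has gradient $T$. The shape operator $A$ of that surface has trace $2M$, and
\begin{equation}\label{structure}
|T|^2=1-\nu^2,\quad \nabla\nu=-AT,\quad K=\det A-b\nu^2,\quad \Delta\nu=(2K-a+b\nu^2)\nu .
\end{equation}

Let $B$ be the traceless part of $A+\frac{b}{2M}T\otimes T$, and let $\pm\beta$, with $\beta\ge0$, be its eigenvalues. By Abresch and Rosenberg \cite{AbRo}, $B$ is the real part of a holomorphic quadratic differential $Q$. In particular, wherever $\beta>0$, the metric $g_0=4M\beta\,g$ is flat and $\Delta\log\beta=2K$.

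\begin{pro}\label{sinh}
Wherever $\beta>0$, the complex function
$$
W=\log\left(\sqrt a+i\sqrt b\,\nu\right)-\tfrac12\log(4M\beta)
$$
satisfies $\Delta_{g_0}W+\frac12\sinh2W=0$.
\end{pro}

\begin{proof}
Put $\phi=\sqrt a+i\sqrt b\,\nu$, $\gamma=|\phi|^2/(4M)$ and $B_T=\langle BT,T\rangle$. Then $A=B+(2M-\gamma)\mathrm{Id}-\frac b{2M}T\otimes T$, and \eqref{structure} gives
\begin{equation}\label{gradnu}
\nabla\nu=-(B+\gamma)T,\qquad 2K=a-b\nu^2-2(\gamma^2+\beta^2)+\frac bMB_T .
\end{equation}
Let $Y=2K-a+b\nu^2$, so that $\Delta\nu=Y\nu$. Since $i\sqrt b\,\nu/\phi-\frac12=-2M\gamma/\phi^2$, we have
$$
\Delta\log\phi-K=\frac{i\sqrt b\,Y\nu}{\phi}+\frac{b|\nabla\nu|^2}{\phi^2}-K=\frac{b|\nabla\nu|^2-2M\gamma Y}{\phi^2}-\frac{a-b\nu^2}2 .
$$
By \eqref{gradnu}, $|\nabla\nu|^2=(1-\nu^2)(\gamma^2+\beta^2)+2\gamma B_T$. Hence the terms in $B_T$ cancel in the last numerator, which equals
$$
\left(b(1-\nu^2)+4M\gamma\right)(\gamma^2+\beta^2)=4M^2(\gamma^2+\beta^2).
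$$
Now $4M^2\gamma^2/\phi^2=\bar\phi^2/4$ and $2(a-b\nu^2)=\phi^2+\bar\phi^2$. Therefore
$$
\Delta W=\Delta\log\phi-K=\frac{4M^2\beta^2}{\phi^2}-\frac{\phi^2}4=-2M\beta\sinh2W. \qedhere
$$
\end{proof}

Let $d\zeta$ be a holomorphic $1$-form with $g_0=|d\zeta|^2$. For $\mu\in\C\setminus\{0\}$ consider the $\mathfrak{sl}_2(\C)$-valued $1$-form
\begin{equation}\label{lax}
\alpha_\mu=\frac14\begin{pmatrix}2W_\zeta&i\mu e^{W}\\ i\mu e^{-W}&-2W_\zeta\end{pmatrix}d\zeta+\frac14\begin{pmatrix}-2W_{\bar\zeta}&i\mu^{-1}e^{-W}\\ i\mu^{-1}e^{W}&2W_{\bar\zeta}\end{pmatrix}d\bar\zeta .
\end{equation}
This is the usual Lax form of the sinh-Gordon equation. The off-diagonal entries of $d\alpha_\mu+\alpha_\mu\wedge\alpha_\mu$ vanish identically. The diagonal ones are multiples of $W_{\zeta\bar\zeta}+\frac18\sinh2W$, so they vanish by Proposition \ref{sinh}. Thus the trace of the monodromy of $d\Psi=\Psi\alpha_\mu$ along a closed curve depends only on the free homotopy class of the curve.

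\section{Graphs over the vertical cylinder}\label{sec3}

From now on we assume that $\sqrt{1+c^2}\notin\Z$. This holds in both items of Theorem \ref{teo2}.

\subsection{Basic formulas.}
On $\mathcal{C}$ we have $\lambda x_0=1/\sqrt a$. With the rescaled height $t=\sqrt a\,z$, its metric satisfies
$$
a\,g=d\vartheta^2+(dt-c\,d\vartheta)^2 .
$$
We orient $\mathcal{C}$ by the inner normal. Then $\xi=\sqrt a\,\partial_t$ and $\eta\times\xi=\sqrt a\,(\partial_\vartheta+c\,\partial_t)$. By \eqref{defT} and \eqref{gradnu},
\begin{equation}\label{cyl}
T=\frac{\sqrt a}{M}\left(\tau(\partial_\vartheta+c\,\partial_t)+H\partial_t\right),\qquad\beta=\frac a{4M},\qquad g_0=a\,g,\qquad W=0 .
\end{equation}

The Jacobi operator of $\mathcal{C}$ is $\Delta+a=aL$, where
$$
L=(\partial_\vartheta+c\,\partial_t)^2+\partial_t^2+1 .
$$
The function $e^{i\theta}$, with $\theta=k\vartheta+\omega t$ and $k\in\Z$, lies in the kernel of $L$ if and only if $(k+c\omega)^2+\omega^2=1$, that is,
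\begin{equation}\label{disp}
\omega=\omega_k^\pm=\frac{-kc\pm\sqrt{1+c^2-k^2}}{1+c^2}.
\end{equation}
These two numbers are real and distinct for $|k|\le N$. For $|k|>N$ they stay at a positive distance from the real axis. So the bounded Jacobi fields are the functions
\begin{equation}\label{modes}
w=\sum_j\left(w_je^{i\theta_j}+\bar w_je^{-i\theta_j}\right),\qquad \theta_j=k_j\vartheta+\omega_jt,\quad w_j\in\C,
\end{equation}
where $(k_j,\omega_j)$ runs over the $2N+1$ pairs $(0,\omega_0^+)$ and $(k,\omega_k^\pm)$, $1\le k\le N$. We call these pairs the \emph{modes}. Exactly one of them has $\omega_j=0$, namely $(1,\omega_1^+)$, and we denote its index by $j=*$. It is spanned by the normal components of $K_1$ and $K_2$.

Green's formula for $L$ involves the pairing
$$
G(f,h)=\int_0^{2\pi}(f\,Dh-h\,Df)\,d\vartheta,\qquad D=(1+c^2)\partial_t+c\,\partial_\vartheta .
$$
It equals $\pm\oint(f*dh-h*df)$ over a circle $\{t=\mathrm{const}\}$. By \eqref{disp},
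\begin{equation}\label{green}
G(e^{-i\theta_j},e^{i\theta_j})=\pm4\pi i\sqrt{1+c^2-k_j^2}\ne0,
\end{equation}
and $e^{-i\theta_j}$ pairs to zero with all the other exponentials in \eqref{modes}.

The next lemma will ensure that $W$ detects every mode other than $*$.

\begin{lem}\label{detect}
Let $s_j=2\left(\tau(k_j+c\omega_j)+H\omega_j\right)$. If $j\ne*$, then $s_j^2\ne b$.
\end{lem}

\begin{proof}
We drop the index and put $p=k+c\omega$ and $s'=2(Hp-\tau\omega)$. Since $p^2+\omega^2=1$, we have $s^2+s'^2=4M^2$, and
$$
2M^2p=\tau s+Hs',\qquad 2M^2\omega=Hs-\tau s' .
$$
Suppose that $s^2=b$. Then $s'^2=a$. From $k=p-c\omega$ and $c=2\tau/(2H+\sqrt a)$ we get
$$
|k|=\frac{\sqrt a\,\left(2M^2+H\sqrt a\pm\tau\sqrt b\right)}{2M^2(2H+\sqrt a)},
$$
where the sign is that of $ss'$. This number is positive, because $\tau\sqrt b<2M^2$.

With the plus sign, the inequality $|k|\le1$ is equivalent to $\tau\sqrt a\le H\sqrt b$. This holds because $H^2b-\tau^2a=-\kappa M^2\ge0$. As $k$ is an integer, we must have $|k|=1$, and so $ss'>0$ and $\kappa=0$. Then $(s,s')=\pm(2\tau,2H)$, which gives $\omega=0$.
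\end{proof}

\subsection{The phase space.}
The graph $\{x=x_0+u(\vartheta,t)\}$ is an $H$-surface if and only if $u$ solves a quasilinear elliptic equation. Its coefficients are smooth functions of $(u,u_\vartheta,u_t)$, and its linearization at $u=0$ is a multiple of $L$. Solving for $u_{tt}$, we write it as
\begin{equation}\label{evol}
U'=\mathcal{L}U+R(U),\qquad U=(u,u_t).
\end{equation}
Let $X=H^5(\mathbb{S}^1)\times H^4(\mathbb{S}^1)$ and $Z=H^6(\mathbb{S}^1)\times H^5(\mathbb{S}^1)$. Then $\mathcal{L}:Z\to X$ is bounded, $R:Z\to X$ is smooth near the origin, $R(0)=0$ and $DR(0)=0$.

We use Mielke's center manifold theorem \cite{Mie}, in the equivariant form of \cite[Chapter 2]{HaIo}.

\begin{teo}[Mielke]\label{mielke}
Consider an equation \eqref{evol} with the above properties, in Hilbert spaces $Z\subset X$. Suppose that the spectrum of $\mathcal{L}$ in some strip around the imaginary axis consists of finitely many imaginary eigenvalues of finite multiplicity. Suppose also that $\|(i\omega-\mathcal{L})^{-1}\|_{X\to X}\le C/|\omega|$ for real $\omega$ with $|\omega|$ large.

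Then, for every $m\ge2$, there are a neighborhood $\mathcal{O}$ of $0$ in $Z$ and a locally invariant $C^m$ manifold $\M\subset Z$ that contains every solution staying in $\mathcal{O}$ for all $t\in\R$. It is a graph over a neighborhood of $0$ in the spectral subspace of the imaginary eigenvalues, and is tangent to this subspace at $0$. If the equation is equivariant under a group acting by isometries on $X$ and $Z$, then $\M$ can be chosen invariant under it.
\end{teo}

The eigenvalues of our operator $\mathcal{L}$ are the numbers $i\omega_k^\pm$, so the spectral hypothesis holds. The resolvent estimate follows by expanding in Fourier series, since $(k+c\omega)^2+\omega^2-1$ is comparable to $k^2+\omega^2$ for large $|\omega|$.

We fix $m=10$, and call $\M$ the \emph{phase space}. Identifying a Jacobi field \eqref{modes} with its Cauchy data at $t=0$, we use $w=(w_j)\in\C^{2N+1}$ as coordinates on $\M$. The flow on $\M$ has the form
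\begin{equation}\label{flow}
w_j'=i\omega_jw_j+O(|w|^2).
\end{equation}
It commutes with the rotations around the axis, which act by $w_j\mapsto e^{ik_j\vartheta}w_j$. By elliptic regularity, each orbit of \eqref{flow} defines a smooth piece of $H$-surface.

\subsection{First integrals.}
We now find one first integral of \eqref{flow} for each mode. The mode $*$ is controlled by the horizontal flux.

\begin{pro}\label{flux}
There is a first integral $F:\M\to\C$, equivariant under rotations, with $F=w_*+O(|w|^2)$.
\end{pro}

\begin{proof}
Let $V$ be a Killing field, and choose a primitive of the closed $2$-form $\iota_V\mathrm{vol}$. On an arbitrary graph $u$, the conormal component of $V$ and this primitive combine into the usual flux $1$-form (see \cite{KKS}). Its differential is $2(H_u-H)\langle V,\eta\rangle\,dA$, where $H_u$ is the mean curvature of the graph. Its period $F_V$ over a circle $\{t=\mathrm{const}\}$ is therefore a first integral.

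Let $f=\langle V,\eta\rangle$ on $\mathcal{C}$, so that $Lf=0$. The linearization of the flux form at $u=0$ has as differential a fixed non-zero multiple of $f\,Lu\,d\vartheta\wedge dt$. By Green's formula there is a constant $C\ne0$ such that, for every function $u$, the difference $DF_V(0)u-C\,G(f,u)$ does not depend on $t$. This difference involves only the germ of $u$ along the circle, and $u$ can be modified so as to vanish near another circle. Hence it is zero.

For $V=K_1,K_2$, the functions $f$ span the mode $*$. The pair $(F_{K_1},F_{K_2})$ is equivariant under rotations, so it vanishes at $w=0$. By \eqref{green}, its differential depends only on $w_*$, and does so isomorphically. We define $F$ by composing with the inverse of this isomorphism.
\end{proof}

The remaining modes are controlled by the monodromy of \eqref{lax}.

\begin{pro}\label{actions}
For each $j\ne*$ there is a first integral $I_j:\M\to\R$, invariant under rotations, with $I_j=|w_j|^2+O(|w|^3)$.
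\end{pro}

\begin{proof}
By \eqref{cyl}, $\beta>0$ on graphs close to $\mathcal{C}$. On them we let $d\zeta$ be a fixed constant multiple of a square root of $Q$. We choose the orientation and the constant so that $d\zeta=d\vartheta+i(dt-c\,d\vartheta)$ on $\mathcal{C}$; then $g_0=|d\zeta|^2$.

The form $\alpha_\mu$ depends smoothly on the $3$-jet of $u$, and the equation expresses this jet along a circle in terms of $U\in Z$. So the monodromy of $\alpha_\mu$ along $\{t=0\}$ is a $C^m$ map $\M\to SL_2(\C)$. Its trace is a first integral, and is invariant under rotations.

Fix $j\ne*$, and write $\theta,k,\omega,s$ for its data. The function $\theta$ has unit gradient for $a\,g$. Hence there is $\mu$ with $|\mu|=1$ and $\mu\,d\zeta=d\theta+i*d\theta$ on $\mathcal{C}$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. On $\mathcal{C}$ we have $\alpha_\mu=\frac i2\sigma_1d\theta$, with solution $\Psi_0=\exp(\frac i2\theta\sigma_1)$ and monodromy $(-1)^k\mathrm{Id}$.

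Write the monodromy at $w\in\M$ as $(-1)^k(\mathrm{Id}+E(w))$. Since its determinant is $1$,
\begin{equation}\label{trace}
-\tr E=\det E=\det E_1+O(|w|^3),
\end{equation}
where $E_1$ is the linear part of $E$. Denoting by a dot the first variation in the direction of the Jacobi field $w$, we have $E_1=\oint\Psi_0\dot\alpha_\mu\Psi_0^{-1}$.

\medskip\noindent\emph{Step 1: the matrix $E_1$.}
The variation of $d\zeta$ contributes to $E_1$ the term $\frac i2\mathrm{Re}(\mu\dot P)\sigma_1$, where $P=\oint d\zeta$. The period $P$ is invariant under the flow and under rotations. Thus $\dot P$ is a linear functional of $w$ that is invariant under translations in $t$ and $\vartheta$. No mode has $k_j=\omega_j=0$, and so $\dot P=0$.

By \eqref{lax}, the variation of $W$ contributes to $\dot\alpha_\mu$ the term
$$
\tfrac i2\left(\sigma_3*d\dot W-\sigma_2\,\dot W*d\theta\right).
$$
Conjugation by $\Psi_0$ sends $\sigma_3$ to $\cos\theta\,\sigma_3+\sin\theta\,\sigma_2$, and $\sigma_2$ to $\cos\theta\,\sigma_2-\sin\theta\,\sigma_3$. Therefore
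$$
E_1=\pm\tfrac i2\left(G(\cos\theta,\dot W)\,\sigma_3+G(\sin\theta,\dot W)\,\sigma_2\right),
$$
and consequently
\begin{equation}\label{detE}
\det E_1=\tfrac14\,G(e^{-i\theta},\dot W)\,G(e^{i\theta},\dot W).
\end{equation}

\medskip\noindent\emph{Step 2: the function $\dot W$.}
By \eqref{gradnu}, $\beta^2|T|^2=|\nabla\nu+\gamma T|^2$. Both $|T|$ and $\gamma$ are constant up to second order in $\nu$, so $\dot\beta=\langle\nabla\dot\nu,T\rangle$. Hence
$$
\dot W=i\sqrt{b/a}\;\dot\nu-\frac{2M}a\langle\nabla\dot\nu,T\rangle .
$$
The function $\dot\nu$ is a non-zero constant multiple of $\partial_tw$. Its component in the mode $j$ is $ne^{i\theta}+\bar ne^{-i\theta}$, where $n$ is a non-zero constant times $\omega w_j$. By \eqref{cyl}, the corresponding component of $\dot W$ is
$$
\frac i{\sqrt a}\left((\sqrt b-s)\,ne^{i\theta}+(\sqrt b+s)\,\bar ne^{-i\theta}\right).
$$
The other modes do not contribute to \eqref{detE}. By \eqref{green} we obtain
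$$
\det E_1=\frac{4\pi^2}a\,(1+c^2-k^2)\,(s^2-b)\,|n|^2 .
$$
Since $\omega\ne0$, and $s^2\ne b$ by Lemma \ref{detect}, this is a non-zero real multiple of $|w_j|^2$. In view of \eqref{trace}, we can take as $I_j$ a constant multiple of $\mathrm{Re}\,\tr E$.
\end{proof}

\section{Proof of Theorem \ref{teo1}}\label{sec4}

The dimension of the space of bounded Jacobi fields was computed in \eqref{modes}. By Propositions \ref{flux} and \ref{actions}, the function
$$
\mathcal{E}=|F|^2+\sum_{j\ne*}I_j=|w|^2+O(|w|^3)
$$
is a first integral of \eqref{flow}. Hence every orbit with $|w(0)|$ small enough is defined for all $t\in\R$, and satisfies $|w(t)|\le2|w(0)|$.

Such an orbit defines an entire solution $u_w$, where $w=w(0)$, with $\|u_w\|_{C^3}\le C|w|$. So its graph belongs to $\A_\delta$ when $|w|<\delta/C$. The solution depends continuously on $w$. Moreover $u_w=w+O(|w|^2)$ on compact sets, by \eqref{flow} and the tangency of $\M$ to the space of Jacobi fields.

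Conversely, let the graph of $u$ belong to $\A_\delta$. By the interior Schauder estimates, the derivatives of $u$ of any fixed order are $O(\delta)$. For small $\delta$, the curve $U(t)$ then stays in the neighborhood $\mathcal{O}$ of Theorem \ref{mielke}, and so it lies in $\M$. Thus $u=u_w$ for a unique $w$, which is the projection of $U(0)$ and depends continuously on $u$. This completes the proof. \hfill$\Box$

\section{Proof of Theorem \ref{teo2}}\label{sec5}

By Section \ref{sec4}, a surface of $\A_\delta$ is determined by one point of its orbit in $\M$. Hence it is preserved by a screw motion around $\{x=0\}$ if and only if its orbit is closed, or reduced to a point, in the quotient of $\M$ by rotations.

\subsection{Non-existence of non-periodic annuli.}
Suppose that $c<\sqrt3$, so that $N=1$. There are three modes, with coordinates $w_*$, $w_0$ (for $k=0$) and $w_1$ (for $k=1$ and $\omega=\omega_1^-$).

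We first remove the mode $*$. For small $q\in\R^2$, the isometry $\exp(q_1K_1+q_2K_2)$ commutes with vertical translations, so it sends small graphs over $\mathcal{C}$ to small graphs. The value of $F$ on the image of $u_w$ is a $C^1$ function of $(q,w)$. Its derivative in $q$ at the origin is invertible, by Proposition \ref{flux}. By the implicit function theorem, we can assume after an isometry that $F=0$.

The set $\{F=0\}$ is a submanifold of $\M$, invariant under the flow and under rotations, with coordinates $(w_0,w_1)$. Its quotient by rotations is the half-space $\{r\ge0\}$, with coordinates $w_0$ and $r=|w_1|^2$. By Whitney's theorem on even functions \cite{Whi}, the integrals $I_0,I_1$ and the induced vector field $Y$ are at least $C^3$ in $(w_0,r)$. We extend them across $r=0$.

At the origin $dI_1=dr$ and $dI_0=0$, so we can use $(w_0,I_1)$ as coordinates. For each small value of $I_1$, the Hessian of $I_0$ in $w_0$ is close to that of $|w_0|^2$. Hence $I_0$ has a single critical point in each plane $\{I_1=\mathrm{const}\}$, and it is a minimum. The small common level sets of $I_0$ and $I_1$ are thus circles or points, and $dI_0,dI_1$ are independent along the circles.

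We claim that $Y$ has no zero with $r\ge0$ on these circles. At such a zero, differentiating $dI_j(Y)=0$ gives $dI_j\circ DY=0$ for $j=0,1$. But $DY$ has rank at least two, by \eqref{flow} and $\omega_0^+\ne0$. So $dI_0$ and $dI_1$ would be dependent there, which proves the claim.

It follows that each orbit of $Y$ is a whole level set, either a circle or a point. The corresponding surface is therefore periodic, and the pair $(I_0,I_1)$ determines it up to a rotation and a vertical translation. This proves Item 1.

\subsection{Existence of non-periodic annuli.}
Suppose now that $c>\sqrt3$, so that $N\ge2$. We consider the surfaces invariant under the rotation of angle $2\pi/N$. They form an invariant submanifold of $\M$, whose coordinates are the $w_j$ with $k_j$ a multiple of $N$. There are three of them: $w_0$, for $k=0$, and $w_\pm$, for $k=N$ and $\omega=\omega_N^\pm$. Let $I_0,I_\pm$ be the corresponding first integrals.

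Put $w=\varepsilon v$. On bounded sets of the variable $v$, the vector field \eqref{flow} and the functions $\varepsilon^{-2}I_j$ depend continuously in the $C^2$ topology on $\varepsilon\in[0,\varepsilon_0]$. At $\varepsilon=0$ they become $v_j'=i\omega_jv_j$ and $|v_j|^2$. By the implicit function theorem, for small $\varepsilon$ the equations
$$
\varepsilon^{-2}I_0=\varepsilon^{-2}I_+=\varepsilon^{-2}I_-=1
$$
define a $3$-torus $\mathcal{T}_\varepsilon$ close to $\{|v_0|=|v_+|=|v_-|=1\}$. It is parametrized by the three arguments, and is invariant under the flow and under rotations. Given $\delta$, all its orbits define surfaces of $\A_\delta$ when $\varepsilon>0$ is small.

The quotient of $\mathcal{T}_\varepsilon$ by rotations is a $2$-torus with angles $\varphi_0=\arg v_0$ and $\varphi_1=\arg(v_+\bar v_-)$. The induced flow satisfies
$$
\varphi_0'=\omega_0^++O(\varepsilon),\qquad\varphi_1'=\omega_N^+-\omega_N^-+O(\varepsilon).
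$$
Its first return map to $\{\varphi_0=0\}$ is a diffeomorphism of the circle that depends continuously on $\varepsilon\in[0,\varepsilon_0]$. Hence its rotation number $\rho(\varepsilon)$ is continuous. By \eqref{disp},
$$
\rho(0)=\frac{\omega_N^+-\omega_N^-}{\omega_0^+}=2\sqrt{1-\frac{N^2}{1+c^2}}\pmod 1,
$$
which is irrational by hypothesis. On each interval $[0,\varepsilon_1]$, the function $\rho$ is either constant or takes a whole interval of values. In both cases, $\rho(\varepsilon)$ is irrational for some $\varepsilon\in(0,\varepsilon_1]$. Fix such an $\varepsilon$, as small as needed. Then \emph{no orbit in the quotient of $\mathcal{T}_\varepsilon$ is closed}.

Let $\Sigma$ be the surface defined by an orbit in $\mathcal{T}_\varepsilon$. We check that it has the properties stated in Item 2.

\medskip\noindent\emph{The isometry group of $\Sigma$ is finite.}
The projection of $\Sigma$ to $\mathbb{M}^2(\kappa)$ is bounded, and is invariant under a non-trivial rotation around the origin. So its circumcenter is the origin, and every isometry that preserves $\Sigma$ preserves the axis. No screw motion around the axis preserves $\Sigma$, because its orbit in the quotient is not closed. A rotation that preserves $\Sigma$ has as angle a multiple of $2\pi/N$, because $w_+\ne0$. Hence the isometry group of $\Sigma$ has at most $2N$ elements.

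\medskip\noindent\emph{No end of $\Sigma$ is asymptotically periodic.}
Suppose that $h^n(\Sigma)$ converges to $\Sigma'$ for some screw motion $h$, around any vertical axis. Then $h$ preserves $\Sigma'$. Write $h^n$ as a rotation $h_n$ around that axis, composed with a vertical translation. Along a subsequence, the rotations $h_n$ converge. Since $\mathcal{T}_\varepsilon$ is compact, we can also assume that the vertical translates of $\Sigma$ converge to a surface $\Sigma''$ defined by an orbit in $\mathcal{T}_\varepsilon$. Then $\Sigma''$ is congruent to $\Sigma'$, so its isometry group is infinite. This contradicts the previous paragraph.

\medskip\noindent\emph{There are uncountably many non-congruent examples.}
A congruence between two of these surfaces preserves the axis, by the same argument with the circumcenter. So a congruence class corresponds to at most two orbits in the quotient of $\mathcal{T}_\varepsilon$. Each of these orbits meets the circle $\{\varphi_0=0\}$ in a countable set, and hence there are uncountably many classes.

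\medskip
This completes the proof of Theorem \ref{teo2}. \hfill$\Box$

\end{document}
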